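# List edge colouring with Δ + Δ^{1/3} polylog Δ colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple graph of maximum degree Δ has list chromatic index at most Δ + O(Δ^{1/3} log^{44} Δ), even in the online setting. This improves the exponent 1/2 of Molloy and Reed and the exponent 2/5 announced by Molloy. The proof extends the kernel method, up to this error, to all simple graphs. We also prove the online List Edge Colouring Conjecture asymptotically for all multigraphs, with a power-saving error term.

## 1. Results

Vizing conjectured that every simple graph of maximum degree Δ has list chromatic index $\chi'_\ell\le\Delta+1$. The previous asymptotic bounds are as follows.

| Source | Bound on $\chi'_\ell-\Delta$ |
|---|---|
| Kahn [9] | $o(\Delta)$ |
| Häggkvist and Janssen [7] | $O(\Delta^{2/3}\sqrt{\log\Delta})$ |
| Molloy and Reed [13] | $O(\Delta^{1/2}\log^4\Delta)$ |
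| Molloy [12], announced in a seminar abstract | $\Delta^{2/5}\operatorname{polylog}\Delta$ |

We work with the online version of list colouring, due to Schauz [14] and Zhu [18]. In each round Lister marks a nonempty set of uncoloured edges, and Painter colours a matching of marked edges. The *paint index* $\chi'_P$ is the least $k$ such that Painter can colour every edge by its $k$th marking. Lister can present the colours of a list assignment one at a time, so $\chi'_\ell\le\chi'_P$.

**Theorem 1.** Every simple graph $G$ of maximum degree $\Delta\ge2$ satisfies
$$\chi'_\ell(G)\le\chi'_P(G)\le\Delta+O(\Delta^{1/3}\log^{44}\Delta).$$

The logarithmic exponent has not been optimised. Vizing's conjecture itself remains open.

Theorem 1 follows from a statement about orientations of the line graph. Fix a linear order $\prec_v$ on the edges at each vertex $v$. Let $d^+(e)$ be the number of edges that precede $e$ at one of its ends.

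**Theorem 2.** For every simple graph of maximum degree $\Delta\ge 2$ and every choice of orders, Painter can ensure that each edge $e$ is marked at most $d^+(e)+O(\Delta^{1/3}\log^{44}\Delta)$ times.

To deduce Theorem 1, embed $G$ in a $2h$-regular graph, where $h=\lceil\Delta/2\rceil$. By Petersen's theorem this graph splits into $h$ 2-factors. Orient their cycles. Give an edge of the $i$th factor rank $i$ at its tail and rank $2h+1-i$ at its head. Then $d^+(e)\le2h-1\le\Delta$.

For a loopless multigraph, the fractional chromatic index is
$$\chi^*=\max\Big\{\Delta,\ \max_{|S|\ge3\text{ odd}}\frac{2|E(S)|}{|S|-1}\Big\}\le\chi' .$$
Kahn [10] proved $\chi'_\ell\le(1+o(1))\chi^*$. For the paint index of general multigraphs, the best bound I know is Schauz's $3\Delta/2$ [14].

**Theorem 3.** Every loopless multigraph with $k=\chi^*\ge2$ satisfies $\chi'_\ell\le\chi'_P\le k+O(k^{3/4}\sqrt{\log k})$.

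**Method.** Galvin [6] colours a kernel of the marked edges in each round, so that $d^+(e)+1$ marks suffice in a bipartite graph. Odd cycles can destroy kernels. McDonald and Puleo [11] overcome this for a restricted class of graphs. They spend spare outdegree to repair Galvin's orientation, and they combine kernels by giving one set of edges priority over another (their Lemma 3.1).

We also use the kernel method, but with fractional kernels, a notion of Aharoni and Holzman [2]. About $\Delta^{1/3}$ spare outdegree buys a fractional kernel that is spread out enough to be rounded accurately in any simple graph. The few edges that rounding treats badly get priority, as in [11, Lemma 3.1]. An adaptive local lemma then makes the strategy deterministic.

## 2. An adaptive local lemma

Fix a graph or multigraph $G$ of maximum degree at most $\Delta$, and a radius $R\ge 1$.

A *process* is a bounded sequence of random steps. Each step has finitely many outcomes, all of positive probability, and a *centre* in $V(G)$. The centre and the distribution may depend arbitrarily on the past. Deterministic steps are allowed.

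A supermartingale is *local at $v$* if it never increases in a step whose centre is at distance more than $R$ from $v$. For a real function $f$ of the outcome, write
$$\mathbb E^*_v[f]\le c$$
if some supermartingale local at $v$ starts at most $c$ and ends at least $f$. Such bounds can be added, multiplied by nonnegative constants, shifted by constants, and composed over successive processes. We write $\mathbb P^*_v$ for indicators of events.

**Lemma 4.** Suppose each vertex has a potential $P_v\ge0$, initially 1. Suppose that in every round of a game Painter has a process whose resulting potentials satisfy $\mathbb E_v^*[P'_v]\le P_v$ for all $v$. Then Painter can choose the outcomes so that $P_v\le\Delta^{O(R)}$ always holds for all $v$.

The proof keeps a vector in Shearer's region [16], as does the rounding algorithm of Harvey, Srivastava and Vondrák [8].

*Proof.* Let $\Gamma$ join the vertices of $V=V(G)$ at distance at most $2R$. Its maximum degree is at most $D=\Delta^{O(R)}$. For $p\ge0$ and $S\subseteq V$, put
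$$Z_S(p)=\sum_{I\subseteq S\text{ independent in }\Gamma}\ \prod_{i\in I}(-p_i).$$
For $i\in S$ we have
$$Z_S=Z_{S-i}-p_iZ_{S\setminus N_\Gamma[i]}.\tag{1}$$
Call $p$ *good* if every $Z_S(p)$ is positive. A good vector has all coordinates below 1.

The constant vector $p_0=1/(3(D+1))$ is good. Indeed, induction using (1) and $(1+1/D)^D<3$ gives $Z_S\ge\frac D{D+1}Z_{S-i}>0$.

Let $p$ be good. Let $p'\ge0$ be random, equal to $p$ outside a clique $Q$ of $\Gamma$, with $\mathbb Ep'\le p$. Then
$$Z_V(p')=Z_{V\setminus Q}(p)-\sum_{i\in Q}p'_iZ_{V\setminus N_\Gamma[i]}(p),$$
so some outcome has $Z_V(p')\ge Z_V(p)>0$. On the segment from $p$ to this $p'$, the function $Z_V$ is affine and hence positive. At a first non-good point of the segment, all $Z_S$ would be nonnegative and some $Z_T$ would vanish. Then (1) would give $Z_V\le Z_T=0$, a contradiction. So $p'$ is good. In particular, lowering coordinates one at a time preserves goodness.

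Apply this to $p_0$ times the vector of local supermartingales. These are nonnegative because their final values are. In each step, only coordinates within distance $R$ of the centre can increase, and they form a clique of $\Gamma$. So Painter can keep the vector good, which gives $P_v<1/p_0$. ∎

## 3. Merging matchings

The next lemma is a local form of swap rounding [3].

**Lemma 5.** Let $h$ be a positive integer with $10h\le R$. Suppose we are given $N=2^j$ matchings, and each edge $e$ lies in a fraction $z_e$ of them. There is a process producing a matching $M$ within their union such that
$$\mathbb E_v^*[-1_{e\in M}]\le-(1-j/h)z_e$$
whenever $v$ is within distance $R/2$ of $e$.

*Proof.* Perform $j$ levels. At each level, pair up the current matchings and do the following for each pair.

1. Divide each component of the symmetric difference that has at least $h$ edges into consecutive segments of between $h$ and $2h$ edges. For each segment, in one step, delete a uniformly random edge from its matching.
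2. The remaining components have at most $4h$ edges. For each one, in one step, choose one of its two sides by a fair coin, and let both matchings use that side.

The two matchings are now equal, and we keep one.

Give each copy of $e$ in a current matching the value $(1-1/h)^i$. Here $i$ counts the levels in which that copy has yet to pass through step 1. The total value divided by the current number of matchings is a submartingale. It decreases only in steps near $e$. It starts at least $(1-j/h)z_e$ and ends at $1_{e\in M}$. ∎

## 4. Painter's strategy

In Sections 4–6, $G$ is simple and Δ is large. Bounded Δ is covered by greedy play. Put
$$A=\Delta^{1/3},\qquad \Lambda=\log\Delta,\qquad \beta=\Lambda^{22}/A,\qquad R=A\Lambda^2 .$$

A *fractional matching* is a vector $x\ge0$ on the edges whose loads $\ell_v=\sum_{e\ni v}x_e$ are at most 1. A vertex is *saturated* if $\ell_v=1$. For $e=uv$ define
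$$p_v(e)=\sum_{f\prec_ve}x_f,\qquad m_e=p_u(e)+p_v(e)+Ax_e-1 .$$
With $A$ replaced by 1, the inequality $m_e\ge0$ is the domination condition for a fractional kernel. The factor $A$ represents the spare outdegree.

The following proposition is proved in Sections 5 and 6.

**Proposition 6.** Let $x$ be a fractional matching with $x_e\le2/A$ and $0\le m_e\le3$ on its support. There is a process producing a matching $M\subseteq\operatorname{supp}x$ such that, for every vertex $v$:

**(a)** $\mathbb E_v^*[-1_{e\in M}]\le-(1-\beta)x_e+\Delta^{-10}$ for every edge $e$ at $v$ or at a neighbour of $v$;

**(b)** if $v$ is saturated, then $\mathbb P_v^*(M\text{ misses }v)\le\beta\big(1/A+\sum_{e\ni v}x_em_e\big)$.

### Proof of Theorem 2

Each edge has a weight $\tau_e$, initially $1/\Delta$. An edge becomes *urgent* when its weight exceeds $1/A$. Its weight is then frozen forever, even after it is coloured.

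In each round, Painter first colours a maximal matching of marked urgent edges. Let $F$ be the set of marked non-urgent edges disjoint from this matching.

**The fractional kernel.** For $x\in[0,1]^F$ and $e=uv\in F$, let $\xi_e(x)$ be the positive root of
$$\xi\,\big(p_u(e)+p_v(e)+A\xi-1-3\beta\big)=\tau_e .$$
By Brouwer's theorem, there is an $x$ satisfying
$$x_e=\min\{\xi_e(x),\ (1-p_u(e))^+,\ (1-p_v(e))^+\}\qquad(e=uv\in F).$$
Set $x=0$ outside $F$. Considering the last positive edge at each vertex shows that $x$ is a fractional matching.

For $e\in F$ put $s_e=m_e-3\beta$ and $a_e=x_es_e^+$. Call $e$ *safe* if $p_w(e)+x_e=1$ at some end $w$. The fixed-point equation gives
$$0\le a_e\le\tau_e,\qquad a_e=\tau_e\ \text{ unless $e$ is safe}.\tag{2}$$

We check the hypotheses of Proposition 6. We have $Ax_es_e\le A\tau_e\le1$ and $s_e\ge Ax_e-1-3\beta$. Hence $Ax_e\le2$, and so $m_e\le3$. If $e$ is safe then $m_e\ge(A-1)x_e\ge0$. Otherwise $s_e>0$, so $m_e>0$.

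Painter colours a matching $M$ produced by Proposition 6, with the outcome to be chosen by Lemma 4. Let $d_e\in\{0,1,2\}$ count the edges of $M$ that precede $e$ at one of its ends. Set $\tau_e=0$ for $e\in M$. For $e\in F\setminus M$, update
$$\tau_e\leftarrow\tau_e\exp\Big(\frac{a_e}{\tau_e}\cdot\frac{1-d_e}{2A}\Big).\tag{3}$$
Say that $v$ *fails* in this round if it is saturated and missed by $M$.

**The first potential.** Fix $v$ and let $W_v=2A\sum_{e\ni v}\tau_e$. In the following definitions, sums are over the edges of $F$ at $v$:
$$T_v=\sum a_e,\qquad Q_v=\sum a_es_e,\qquad X=\sum a_e(1-d_e+1/A),\qquad Y=2A\sum a_e1_{e\in M}.$$
We have $T_v\le3$, $|X|\le2T_v$ and $0\le Y\le2$. Cauchy–Schwarz gives $T_v^2\le Q_v$.

Since $\exp(z)\le1+z+z^2$ for $|z|\le1$, the new value $W'_v$ satisfies $W'_v-W_v\le X-Y$. With $\lambda=1/20$, the same inequality gives
$$\exp\big(\lambda(W'_v-W_v)\big)\le1+\lambda(X-0.8Y)+8\lambda^2Q_v .$$
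The expression $X-0.8Y$ is affine in the indicators $1_{f\in M}$, with nonpositive coefficients. Proposition 6(a) therefore gives
$$\mathbb E_v^*[X-0.8Y]\le\sum_{e=uv\in F} a_e\big(1-p_u(e)-p_v(e)+3\beta-Ax_e\big)+\Delta^{-5}=-Q_v+\Delta^{-5}.$$
Consequently
$$\mathbb E^*_v\Big[\exp\big(\lambda(W'_v-W_v)+\lambda Q_v/2-\Delta^{-5}\big)\Big]\le1.\tag{4}$$

**The second potential.** If $v$ is saturated, Proposition 6(b) gives
$$\mathbb P^*_v(v\text{ fails})\le\beta(4\beta+T_v)\le(9\beta^2+Q_v)/2 .$$
Hence
$$\mathbb E^*_v\Big[\exp\big(1_{v\text{ fails}}-9\beta^2-Q_v\big)\Big]\le1.\tag{5}$$

Let $P_v$ be the average of two products:

- the product of the exponentials in (4), over the rounds so far in which $F$ has an edge at $v$;
- the product of the exponentials in (5), over the rounds so far in which $v$ is saturated.

By Lemma 4, Painter can keep the logarithm of each product at most $O(A\Lambda^3)$.

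**Counting marks.** Consider any time at which no edge has been marked more than $3\Delta$ times. At most $3\Delta^2$ rounds have involved $v$, and initially $W_v\le2A$. The first product therefore gives
$$W_v+\sum_{\text{rounds}}Q_v=O(A\Lambda^3).$$
In particular, only $O(A\Lambda^3)$ edges at $v$ have ever become urgent.

Let $N_v$ count the failures of $v$. Whenever $v$ is saturated, it either fails or has an edge coloured. So it is saturated in at most $\Delta+N_v$ rounds. The second product gives $N_v\le9\beta^2(\Delta+N_v)+O(A\Lambda^3)$, and hence
$$N_v=O(A\Lambda^{44}).$$

Now consider the rounds in which $e=uv$ is marked but not coloured. If $e\notin F$, an adjacent urgent edge is coloured. This happens $O(A\Lambda^3)$ times. In each of the other rounds,
$$1\le d_e+\frac{a_e}{\tau_e}(1-d_e)+1_{u\text{ or }v\text{ fails}}.\tag{6}$$
This is clear if $a_e=\tau_e$ or $d_e\ge1$. Otherwise, by (2), $e$ is safe at some end $w$. Then $w$ is saturated, and every other support edge at $w$ precedes $e$. Since $d_e=0$ and $e\notin M$, the vertex $w$ fails.

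Sum (6) over these rounds. The first terms total at most $d^+(e)$. By (3), the second terms total at most $2A\log\Delta$, because $\tau_e\le1$. The third terms total at most $N_u+N_v$.

Thus $e$ has been marked at most $d^+(e)+O(A\Lambda^{44})<3\Delta$ times. So the assumed bound of $3\Delta$ is never reached, and Theorem 2 follows. ∎

## 5. Correcting weights by electrical flows

To prove Proposition 6, we select edges slowly at random, in the style of the Rödl nibble. After each selection we restore all vertex constraints exactly. This section shows that the corrections can be made small and local. Put
$$\theta=\Lambda^{-10},\qquad\varepsilon=A^{-2}.$$

A *network* consists of a set $U\subseteq V(G)$ and *links* of three kinds:

- *edges*, which are distinct edges of $G[U]$;
- *stubs*, which have one end;
- *reserves*, which have one end, with exactly one at each vertex.

Write $f\sim e$ if the links $f$ and $e$ share an end, including the case $f=e$. Each link has a conductance $w_f>0$. It also has a vector $b_f\in\mathbb R^U$, with entries $\pm1$ at its ends and 0 elsewhere. For a reserve the sign is $+$. Distances are measured in $G$.

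The network is *admissible* if the following hold at each vertex $v$, where $\kappa_v$ is the conductance of its reserve.

1. The total conductance at $v$ lies in $[1,2]$, and $\kappa_v\ge\varepsilon/2$.
2. Every edge at $v$ has conductance at most $\theta$.
3. The edges at $v$ with conductance above $\theta\kappa_v$ have total conductance at most $3/5$.

**Lemma 7.** In an admissible network, let $z$ be a vector on the links with $|z_f|\le3w_f$, and let $c\in\{0,1\}$. Suppose that for every edge or stub $e$, the vector $\sum_fz_fb_f$ agrees with $cb_e$ at the ends of $e$. Then for each such $e$ there is a vector $z^e$ with the following properties.

**(i)** We have $z^e_e=c$, and $z^e_f=0$ for all other $f\sim e$. Moreover $\sum_fz^e_fb_f=\sum_fz_fb_f$.

**(ii)** For $f\not\sim e$, the number $k_{ef}=(z^e_f-z_f)/w_f$ vanishes unless $f$ is within distance $O(A\Lambda)$ of $e$. Moreover
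$$|k_{ef}|=O(\Lambda^{-4}),\qquad\sum_{e\not\sim f}w_ek_{ef}^2=O(\Lambda^{-8}).$$

**(iii)** For a fixed set of links, the $k_{ef}$ are uniformly continuous in $(w,z)$.

*Proof.* Let $L=\sum_fw_fb_fb_f^{\mathsf T}$, and let $D$ be its diagonal. Then $\operatorname{diag}(\kappa)\preceq L\preceq2D$. Let $L_e$ be the corresponding matrix after deleting the ends of $e$ and all links at them. Its diagonal entries are at least $1-2\theta$.

**Step 1: spread vectors have small energy.** Call $\pi$ *spread* if $\|\pi\|_1=O(1)$ and $\|\pi\|_\infty=O(\theta)$. Put $\|\pi\|_*^2=\pi^{\mathsf T}L^{-1}\pi$. We claim that a spread vector satisfies
$$\|\pi\|_*=O(\Lambda\sqrt\theta)=O(\Lambda^{-4}).\tag{7}$$
The same proof applies with $L_e$ in place of $L$.

The $v$-entry of $\pi-LD^{-1}\pi$ is a signed sum of the terms $w_f\pi_u/D_u$ over edges $f=uv$. Let $\pi''_v$ collect the terms with $w_f\le\theta\kappa_v$, and let $\pi'_v$ collect the others. Thus
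$$\pi=LD^{-1}\pi+\pi''+\pi',\qquad \|\pi'\|_1,\ \|\pi''\|_1\le\|\pi\|_1 .$$
The three parts satisfy the following bounds.

- $\|LD^{-1}\pi\|_*^2\le2\pi^{\mathsf T}D^{-1}\pi=O(\theta)$.
- Since $G$ is simple, $|\pi''_v|=O(\theta\kappa_v)$. Hence $\|\pi''\|_*^2\le\sum_v(\pi''_v)^2/\kappa_v=O(\theta)$.
- By condition 3, $\|\pi'\|_\infty\le\frac23\|\pi\|_\infty$.

Repeat the decomposition with $\pi'$. After $O(\Lambda)$ repetitions the remainder has sup norm at most $\varepsilon\theta$, so its squared $*$-norm is $O(\theta)$. The triangle inequality proves (7).

**Step 2: the exact correction.** The vector
$$\delta^e=\sum_{f\sim e}z_fb_f-cb_e$$
vanishes at the ends of $e$ and is spread. Let $\psi^e=L_e^{-1}\delta^e$, extended by zero to the ends of $e$.

For a vertex $v$, the vector $\pi^v=1_v-LD^{-1}1_v$ is spread. Every vector $\psi$ satisfies
$$\psi_v=\pi^v\cdot\psi+(L\psi)_v/D_v .\tag{8}$$
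Use (8) for $L_e$, together with Cauchy–Schwarz and (7). This gives $\|\psi^e\|_\infty=O(\Lambda^{-8})$.

**Step 3: the variance.** We have
$$L\psi^e=\sum_{f\sim e}(z_f+w_f\,b_f\cdot\psi^e)\,b_f-cb_e .\tag{9}$$
The coefficients in the sum are $O(w_f)$. For any $\pi$, take the inner product of (9) with $\xi=L^{-1}\pi$. Cauchy–Schwarz gives
$$(\pi\cdot\psi^e)^2=O\Big(\sum_{f\sim e}w_f(b_f\cdot\xi)^2+(b_e\cdot\xi)^2\Big).\tag{10}$$
Multiplying by $w_e$ and summing gives
$$\sum_ew_e(\pi\cdot\psi^e)^2=O(\xi^{\mathsf T}L\xi)=O(\|\pi\|_*^2).$$

If $v$ is not an end of $e$, let $w(v,e)\le2\theta$ be the conductance between $v$ and the ends of $e$. By (9), $(L\psi^e)_v=O(w(v,e))$. Also $\sum_ew_e\,w(v,e)^2=O(\theta)$. So (7) and (8) give
$$\sum_ew_e(\psi^e_v)^2=O(\Lambda^{-8}).\tag{11}$$

**Step 4: truncation.** The spectra of $L$ and $L_e$ lie in $[\varepsilon/2,4]$. On this interval, Chebyshev approximation gives a polynomial within $\Delta^{-20}$ of the reciprocal function, of degree $r=O(\varepsilon^{-1/2}\Lambda)=O(A\Lambda)$. As in [4], it follows that the part of $L^{-1}\pi$ at distance more than $r$ from $\operatorname{supp}\pi$ has $\ell_2$-norm at most $\Delta^{-20}\|\pi\|_2$. The same holds for $L_e$.

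Split $\psi^e=\psi^e_{\rm near}+\psi^e_{\rm far}$, where the far part consists of the coordinates at distance more than $r+3$ from $e$. The decay for $L_e$ gives $\|\psi^e_{\rm far}\|_\infty=O(\Delta^{-20})$. Now use (10) with $\pi=1_v$, summed over the links $e$ far from $v$. The decay for $L$ gives
$$\sum_ew_e(\psi^e_{\rm far})_v^2=O(\Delta^{-40}).$$

For $f\not\sim e$, set $z^e_f=z_f+w_f\,b_f\cdot\psi^e_{\rm near}$. Then add $(L_e\psi^e_{\rm far})_v$ to the reserve at each remaining vertex $v$. Define $z^e_f$ for $f\sim e$ as in (i). Since $L_e\psi^e=\delta^e$, property (i) holds.

The vector $L_e\psi^e_{\rm far}=\delta^e-L_e\psi^e_{\rm near}$ is supported within distance $r+4$ of $e$. The entries of $L_e$ are bounded in absolute value by those of $L$, whose absolute row sums are at most 4. Since $\kappa_v\ge\varepsilon/2$, the additions to the reserves are negligible in both bounds of (ii). So Step 2 and (11) prove (ii). Property (iii) follows from the formulas, since $L_e\succeq(\varepsilon/2)I$. ∎

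## 6. Proof of Proposition 6

The first stage removes all but about an $\eta$ fraction of the vertices, and it gives (a). It also maintains a flow. In the second stage, this flow certifies that almost all remaining saturated vertices can be matched. Put
$$\zeta=\frac{16}{\theta(A-1)},\qquad\eta=\frac{16\zeta}\theta=O(\Lambda^{20}/A).$$

### 6.1 The initial weights and flow

For each vertex define
$$\rho_v=\sum_{e\ni v}x_e^2,\qquad g_v=\zeta(A-1)\rho_v,\qquad g'_v=\zeta\sum_{e\ni v}x_em_e,\qquad\sigma_v=\varepsilon+\tfrac12g_v+2g'_v .$$
Then $8\rho_v/\theta\le\sigma_v\le8\zeta$.

Form a network on $V(G)$ with the following links and weights $y$.

- Each $e\in\operatorname{supp}x$ is an edge, of weight $x_e\big(1-\varepsilon-\frac12\zeta(A-1)x_e-2\zeta m_e\big)\ge(1-8\zeta)x_e$.
- Each unsaturated $v$ has a stub, of weight $(1-\varepsilon)(1-\ell_v)$.
- The re&#115;erve at $v$ has weight $\sigma_v$.

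The weights at each vertex sum to 1.

Define a flow $\phi$ as follows. Out of $v$, send $\zeta x_e(p_v(e)-p_u(e))$ along each edge $e=uv$, and $\zeta\ell_v(1-\ell_v)$ along the stub. Into $v$, send $h_v=g_v-g'_v$ along the reserve.

This flow is conserved. To see this, use the identity $2\sum_{e\ni v}x_ep_v(e)=\ell_v^2-\rho_v$, familiar from stable matching polytopes [1]. It gives
$$\sum_{e=uv}x_e\big(p_v(e)-p_u(e)\big)=(A-1)\rho_v-\sum_{e\ni v}x_em_e-\ell_v(1-\ell_v).$$
We also record that
$$-\tfrac12\le h_v/\sigma_v\le2,\qquad\tfrac32\sigma_v-h_v\le4g'_v+2\varepsilon .\tag{12}$$

Call an edge $f$ *heavy at $v$* if $x_f>2\rho_v$. Let $H_v$ be the current total weight of the heavy edges at $v$. Initially $H_v\le1/2$.

### 6.2 The first stage

Time $t$ runs from 0 to $\log(1/\eta)\le\Lambda$ in tiny increments $\delta$. Vertices still in the network are called *live*. From now on, $\kappa_v$ denotes the current $y$-weight of the reserve at $v$. Define
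$$\omega_f=\frac{\phi_f}{\eta\exp(t)\,y_f}\ \text{ for edges and stubs},\qquad \omega_v=\frac{\text{inflow along the reserve at }v}{\kappa_v}.$$

At every live vertex we maintain total weight 1, flow conservation, and the following invariants.

**(I1)** Each edge has $y_f\le2x_f\exp(t)$, and $\frac12\sigma_v\exp(t)\le\kappa_v\le2\sigma_v\exp(t)$.

**(I2)** Each edge or stub has $|\omega_f|\le1$, and $|\omega_v-h_v/\sigma_v|\le1/2$.

**(I3)** $H_v\le3/5$.

By (I1), all edges and reserves have weight at most $\theta$. An edge that is not heavy at $v$ has weight at most $4\rho_v\exp(t)\le\theta\kappa_v$. So Lemma 7 applies in two ways.

- Take $w=z=y$, all signs positive, and $c=1$. This gives vectors $y^e$.
- Take oriented incidence vectors, $z=\phi/(\eta\exp(t))$, and $c=0$. Take $w=y$, except that the reserve at $v$ has conductance $\kappa_v/(\eta\exp(t))\in[\kappa_v,\theta]$. After rescaling, this gives conserved flows $\phi^e$.

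Before each time increment, perform a *sweep*. A sweep has one step for each edge or stub $e$ that is still present at its turn. The step is centred at an end of $e$. With $q=\delta y_e$, it is as follows.

- With probability $q$, *select* $e$. Replace $(y,\phi)$ by $(y^e,\phi^e)$, and remove the ends of $e$ with their links. If $e$ is an edge, put it in $M$.
- Otherwise, replace $(y,\phi)$ by $\big((y,\phi)-q(y^e,\phi^e)\big)/(1-q)$.

This is a martingale step. It preserves positivity, total weight 1 and flow conservation at the remaining vertices.

**Monitors.** Let $\Pi_f$ be the product of $(1-q)^{-1}$ over the past steps whose link meets $f$. Let $n_f$ count the past steps at $f$ itself. For each link define
$$\hat y_f=\frac{y_f}{y_f(0)\,\Pi_f\,(1-\delta)^{n_f}},\qquad
\hat\phi_f=\begin{cases}\phi_f/(\eta\, y_f(0)\,\Pi_f)&\text{for an edge or stub},\\ \phi_f/(\sigma_v\Pi_f)&\text{for the reserve at }v.\end{cases}$$
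These are unchanged by a non-selection at a link meeting $f$. When $f$ is removed, freeze them at their last values. They are then martingales.

Let $\hat H_v$ be the sum of the changes to $H_v$ made by steps whose link is not at $v$, while $v$ is live. This is also a martingale. The *monitors* of $v$ are $\hat H_v$ and the $\hat y_f,\hat\phi_f$ for the links $f$ at $v$.

After each step, *discard* every live vertex that has a monitor more than $1/\Lambda$ from its initial value. An edge from a discarded vertex to a live vertex becomes a stub, and keeps its weight, flow and monitors. The other links of discarded vertices are removed. This preserves total weight and flow conservation at the live vertices, and it cannot increase any $H_v$.

**The invariants hold.** At most $|V(G)|$ sweeps remove a vertex. In every other sweep the state changes by $O_G(\delta)$. So, in sums of $q$ times a bounded uniformly continuous function of the state, we may ignore the former sweeps. In each of the others we may use the state at the start of the sweep. The total error tends to zero with $\delta$, uniformly over all outcomes. Choose $\delta$ so small that these errors are below $\Delta^{-1}$.

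Assume the invariants have held so far. The edges and stubs meeting $f$ have total weight $2-O(\theta)$ if $f$ is an edge, and $1-O(\theta)$ if $f$ is a reserve. Hence
$$\Pi_f=(1+o(1))\exp(2t)\ \text{ for edges},\qquad\Pi_f=(1+o(1))\exp(t)\ \text{ for reserves}.\tag{13}$$
Also $(1-\delta)^{n_f}=(1+o(1))\exp(-t)$ for edges and stubs. At live vertices $\hat y_f=1+o(1)$, so (I1) follows.

Each $\omega$ equals $1+o(1)$ times the corresponding $\hat\phi$. Initially $\hat\phi_f=O(\zeta/\eta)=o(1)$ for edges and stubs, and $\hat\phi_f=h_v/\sigma_v$ for reserves. This gives (I2).

A non-selection of a link $e$ at $v$ changes $H_v$ by $q(H_v-1_{e\text{ a heavy edge at }v})/(1-q)$. To first order, these changes sum over a sweep to $-\delta\kappa_vH_v\le0$. Thus $H_v\le\frac12+1/\Lambda+o(1)$, which gives (I3).

**Discarding is rare.** We claim that each monitor has increments $O(\Lambda^{-4})$ and total conditional variance $O(\Lambda^{-7})$.

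For $\hat y_f$ and $\hat\phi_f$, selecting $e\not\sim f$ causes a jump of $(1+o(1))k_{ef}$, with $k_{ef}$ from the corresponding application of Lemma 7. Selecting a link $e$ not at $v$ changes $\hat H_v$ by at most
$$\sum_{f\ni v,\ f\sim e}y_f+\sum_{f\ni v,\ f\not\sim e}y_f|k_{ef}| .$$
The first sum is at most $2\theta$, and its square summed with weights $y_e$ is $O(\theta)$. In all cases, Lemma 7(ii) and Cauchy–Schwarz bound the variance per sweep by $O(\delta\Lambda^{-8})$. This proves the claim.

For a monitor $X$ with accumulated conditional variance $\mathcal V$, both
$$\exp\big(\pm\Lambda^3(X-X_0)-\Lambda^6\mathcal V\big)$$
are supermartingales. They change only in steps within distance $O(A\Lambda)$ of the vertex. A deviation of $1/\Lambda$ makes one of them at least $\exp(\Lambda^2-1)$. Stop them at that moment. Each vertex has $O(\Delta)$ monitors, so
$$\mathbb P_v^*(u\text{ is discarded})\le\Delta^{-12}\quad\text{whenever }\operatorname{dist}(u,v)\le2.\tag{14}$$

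For an edge or reserve $f$, the product $\Pi_f\cdot1_{\text{all ends of }f\text{ are live}}$ is a local supermartingale. By (13), at the end of the stage,
$$\mathbb P_v^*(v\text{ is live})\le2\eta,\qquad\mathbb P_v^*(\text{both ends of }e\text{ are live})\le2\eta^2,\tag{15}$$
for every support edge $e$ at $v$ or at a neighbour of $v$.

**Proof of (a).** We may assume $x_e>0$. Let $Y_e=y_e$ while $e$ is an edge. Set $Y_e=1$ if $e$ is selected, and $Y_e=0$ if another selection removes it. Freeze $Y_e$ if an end is discarded. This is a local martingale in $[0,1]$. At the end of the stage,
$$1_{e\in M}\ge Y_e-1_{\text{an end is discarded}}-(2x_e/\eta)\,1_{\text{both ends are live}}.$$
By (14) and (15),
$$\mathbb E_v^*[-1_{e\in M}]\le-(1-8\zeta-4\eta)x_e+2\Delta^{-12}.$$
The second stage only adds edges to $M$, so (a) follows.

### 6.3 The second stage

Let $J$ be the graph of the remaining vertices and edges. Let $\nu_v$ be the total stub weight at $v$, and put
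$$\alpha_v=(1-\omega_v)^+\kappa_v+2\nu_v .$$
Now $\eta\exp(t)=1$. So (I2) and (12) give $|\phi_f|\le y_f$ on edges and stubs, and $\omega_v\ge-1$.

**Claim.** Let $K_1,\dots,K_j$ be odd components of $J-Z$, with union $K$. Then $j\le|Z|+\sum_{v\in K}\alpha_v$.

*Proof.* The edges from a vertex $v\in K_i$ into $K_i$ have total weight at most $1-1/|K_i|$. This is clear if $|K_i|=1$ or $\kappa_v\ge1/|K_i|$. Otherwise their weight is at most $3/5+|K_i|\theta\kappa_v\le2/3$, which suffices.

Let $B$ be the weight of the edges leaving $K\cup Z$. All of them leave from $Z$. We obtain three inequalities:
$$j\le y(K,Z)+\kappa(K)+\nu(K),$$
$$y(K,Z)\le|Z|-\kappa(Z)-\nu(Z)-B,$$
$$\sum_{v\in K\cup Z}\omega_v\kappa_v\le B+\nu(K)+\nu(Z).$$
The first follows from the preceding bound, the second from the total weights at $Z$, and the third from flow conservation. Add them and use $\omega_v\ge-1$ on $Z$. ∎

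We use two classical facts (see [5, 15]).

- The vertex sets of $J$ that can be covered by a matching form a matroid. The rank of $T$ is $\min_Z(|T|+|Z|-j)$, where $j$ counts the odd components of $J-Z$ contained in $T$.
- In any matroid, suppose nonnegative integers $n_v$ satisfy $\sum_{v\in T}n_v\le N\operatorname{rank}(T)$ for all $T$. Then there are $N$ independent sets covering each $v$ at least $n_v$ times.

By the Claim, $\operatorname{rank}(T)\ge\sum_{v\in T}(1-\alpha_v)$. Let $N$ be a power of two in $[A,2A)$, and take $n_v=\lfloor N(1-\alpha_v)\rfloor^+$. We obtain $N$ matchings of $J$ such that each $v$ is missed by a fraction at most $\alpha_v+1/N$ of them.

Merge these matchings by Lemma 5 with $h=\lceil A\rceil$, and add the result to $M$. In this stage, each live vertex $v$ satisfies
$$\mathbb P^*_v(v\text{ is missed})\le\alpha_v+O(\Lambda/A).$$

**Proof of (b).** Let $v$ be saturated, and suppose that neither $v$ nor any neighbour was discarded. Then $v$ never had a stub, so after the first stage it is either matched or live. If it is live, (I1), (I2) and (12) give
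$$\alpha_v\le2(4g'_v+2\varepsilon)/\eta .$$
Compose the two stages and use (14) and (15):
$$\mathbb P_v^*(M\text{ misses }v)=O\big(\Delta^{-11}+g'_v+\varepsilon+\eta\Lambda/A\big)\le\beta\Big(\frac1A+\sum_{e\ni v}x_em_e\Big).$$
This proves Proposition 6, and with it Theorems 1 and 2. ∎

## 7. Multigraphs: proof of Theorem 3

We use Scheide's theorem [17]: every loopless multigraph satisfies
$$\chi'\le\max\big\{\Delta+\sqrt{\Delta/2},\ \lceil\chi^*\rceil\big\}.$$

We may assume that $k=\chi^*(G)$ is large. In this section put $\varepsilon=Ck^{-1/4}\sqrt{\log k}$, for a large constant $C$, and $B=\varepsilon k$. Let $N$ be a power of two in $[k^3,2k^3)$. Put $h=\lceil(\log_2N)/\varepsilon\rceil$ and $R=10h$.

A *constraint at $v$* is an edge set $T$ of one of two kinds:

- the star at $v$, with capacity $c_T=1$;
- the set $E(S)$ for a connected odd set $S\ni v$ with $3\le|S|\le1/\varepsilon$, with capacity $c_T=(|S|-1)/2$.

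There are $k^{O(1/\varepsilon)}$ constraints at each vertex.

Give every edge the weight $y_e=(1-2\varepsilon)/k$. Initially each constraint has total weight $y_0(T)\le(1-2\varepsilon)c_T$. We maintain
$$y(T)\le(1-\varepsilon)c_T\quad\text{for all constraints }T.\tag{16}$$

Condition (16) implies $y(E(S))\le(|S|-1)/2$ for every odd set $S$. If $|S|>1/\varepsilon$, this follows from the stars. Otherwise, apply (16) to one odd component of $S$ (a singleton has no edges), and use the stars on the rest.

An edge becomes urgent when $y_e>1/B$, and its weight is then frozen forever. By (16), at most $B$ edges at a vertex ever become urgent. Give the urgent edges priority and define $F$ as in Section 4.

Take $\lfloor Ny_e\rfloor$ copies of each $e\in F$. By Scheide's theorem they split into $N$ matchings. Lemma 5 produces a matching $M\subseteq F$ with
$$\mathbb E_v^*[-1_{e\in M}]\le-(1-2\varepsilon)y_e$$
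for every $e\in F$ in a constraint at $v$. Painter colours $M$ and sets its weights to zero. For $e\in F\setminus M$, she increases $y_e$ by $(1-3\varepsilon)y_e^2$.

Fix a constraint $T$ at $v$. Using the old weights, put
$$\Sigma=\sum_{e\in T\cap F}y_e^2,\qquad Y=\sum_{e\in T\cap M}y_e\le c_T/B,\qquad\lambda_T=\varepsilon B/c_T .$$
The change in $y(T)$ is at most $(1-3\varepsilon)\Sigma-Y$. Since $\lambda_TY\le\varepsilon$, we have $\exp(-\lambda_TY)\le1-(1-\varepsilon)\lambda_TY$. Hence
$$\mathbb E_v^*[\exp(-\lambda_TY)]\le\exp\big(-(1-3\varepsilon)\lambda_T\Sigma\big).$$

So Lemma 4 applies when $P_v$ is the average of $\exp\big(\lambda_T(y(T)-y_0(T))\big)$ over the constraints at $v$. Painter can therefore keep
$$y(T)-y_0(T)\le\frac{O(h\log k)}{\lambda_T}=O\Big(\frac{\log^2k}{\varepsilon^3k}\Big)c_T\le\varepsilon c_T,$$
provided $C$ is large enough. This maintains (16).

Each round with $e\in F\setminus M$ lowers $1/y_e$ by at least $1-4\varepsilon$. Since $1/y_e$ starts at $k/(1-2\varepsilon)$, there are at most $k+O(\varepsilon k)$ such rounds. In every other round in which $e$ is marked but not coloured, an adjacent urgent edge is coloured. That happens at most $2B$ times. So every edge is marked at most $k+O(\varepsilon k)$ times. ∎

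## References

1. H. Abeledo and U. Rothblum, Stable matchings and linear inequalities, *Discrete Appl. Math.* 54 (1994).
2. R. Aharoni and R. Holzman, Fractional kernels in digraphs, *J. Combin. Theory Ser. B* 73 (1998).
3. C. Chekuri, J. Vondrák and R. Zenklusen, Multi-budgeted matchings and matroid intersection via dependent rounding, *Proc. SODA* (2011).
4. S. Demko, W. Moss and P. Smith, Decay rates for inverses of band matrices, *Math. Comp.* 43 (1984).
5. J. Edmonds and D. R. Fulkerson, Transversals and matroid partition, *J. Res. Nat. Bur. Standards* 69B (1965).
6. F. Galvin, The list chromatic index of a bipartite multigraph, *J. Combin. Theory Ser. B* 63 (1995).
7. R. Häggkvist and J. Janssen, New bounds on the list-chromatic index of the complete graph and other simple graphs, *Combin. Probab. Comput.* 6 (1997).
8. N. Harvey, P. Srivastava and J. Vondrák, Computing the independence polynomial: from the tree threshold down to the roots, arXiv:1608.02282.
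9. J. Kahn, Asymptotically good list-colorings, *J. Combin. Theory Ser. A* 73 (1996).
10. J. Kahn, Asymptotics of the list-chromatic index for multigraphs, *Random Structures Algorithms* 17 (2000).
11. J. McDonald and G. J. Puleo, The list chromatic index of simple graphs whose odd cycles intersect in at most one edge, arXiv:1507.05933.
12. M. Molloy, An improved bound for the List Colouring Conjecture, seminar abstract, UC San Diego, mathweb.ucsd.edu/~combosem/abstract-Molloy24_May.pdf.
13. M. Molloy and B. Reed, Near-optimal list colorings, *Random Structures Algorithms* 17 (2000).
14. U. Schauz, Mr. Paint and Mrs. Correct, *Electron. J. Combin.* 16 (2009), R77.
15. A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
16. J. B. Shearer, On a problem of Spencer, *Combinatorica* 5 (1985).
17. D. Scheide, Graph edge colouring: Tashkinov trees and Goldberg's conjecture, *J. Combin. Theory Ser. B* 100 (2010).
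18. X. Zhu, On-line list colouring of graphs, *Electron. J. Combin.* 16 (2009), R127.
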